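\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\sd}{{\mathsf d}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\cor}[1]{\langle #1\rangle}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

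\begin{document}

\title[$\Pi$-Stability Conjecture for Quotient Singularities]
{$\Pi$-Stability Conjecture for All Gorenstein Quotient Singularities of Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite subgroup $G\subset SL(3,\bC)$, we prove that the quantum central charge of $[\bC^3/G]$ lifts to Bridgeland stability conditions wherever the equivariant quantum product continues analytically, away from the root hyperplanes of the transverse ADE singularities. The proof combines Tseng's formula for Hurwitz-Hodge integrals with a maximum principle for stability conditions. It needs no mirror for $G$.
\end{abstract}
\maketitle

\section{Introduction}

Let $V=\bC^3$, let $G\subset SL(V)$ be a finite group, and let $\cX=[V/G]$. The McKay correspondence compares $\cX$ with a crepant resolution of $V/G$ in two ways. The derived categories are equivalent \cite{BKR}. The Gromov-Witten theories should agree after analytic continuation, by the Crepant Resolution Conjecture (CRC) of Ruan \cite{Rua} and Bryan-Graber \cite{BG}. String theory gives a single explanation for both: the category stays fixed along the path of continuation, and what varies is a notion of stability, called $\Pi$-stability by Douglas \cite{Dou}. Bridgeland \cite{Bri1} made this notion precise, and Iritani \cite{Iri1} expressed the expected central charge through genus zero invariants.

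For $\cX$ the prediction is as follows. Let $\cD$ be the bounded derived category of coherent sheaves on $\cX$ supported at the origin. Its standard heart $\cA$ has simple objects $S_\rho=\cO_0\otimes\rho$, and its Grothendieck group is the representation ring $R(G)$. Write the eigenvalues of $g\in G$ as $e^{2\pi i\theta_j(g)}$ with $0\leq\theta_j(g)<1$, and put $\age g=\sum_j\theta_j(g)$. The space $H^2_{orb}(\cX)$ has coordinates $x_g$ indexed by the conjugacy classes of age one. The quantum central charge is
\begin{equation}\label{eqn:Z}
Z_x(S_\rho)=\frac1{|G|}\sum_{g\in G}\frac{\chi_\rho(g)\,J_g(x)}{\prod_j\Gamma(1-\theta_j(g))},
\end{equation}
where $J_g$ are the components of the $J$-function. Thus $J_1=1$, and $J_g=x_g$ in age one. In age two, $J_g$ is a generating series of Hurwitz-Hodge integrals.

Some parameters have to be left out. If a line $\ell\subset V$ has a nontrivial pointwise stabilizer $G_\ell\subset SL(2,\bC)$, then $R(G_\ell)$ is an affine root lattice. By a {\em root} we mean a class $\Ind\alpha\in R(G)$ induced from a real root $\alpha$ of some $R(G_\ell)$. By (\ref{eqn:Z}),
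$$2\pi i\,Z_x(\Ind\alpha)=\frac{2\pi i\dim\alpha}{|G_\ell|}+\frac1{|G_\ell|}\sum_{1\neq g\in G_\ell}\sqrt{\chi_V(g)-3}\;\chi_\alpha(g)\,x_g .$$
This is the change of variables in the CRC for $\bC^2/G_\ell$. We call its zero loci the {\em root hyperplanes}. For cyclic $G_\ell$ they are the singularities of the polylogarithms in Zhou's formula \cite{Zho}.

Let $\bC^*$ act on $V$ by scaling. Take the maximal Riemann domain over the complement of the root hyperplanes to which equivariant quantum multiplication by $H^2_{orb}(\cX)$ continues from $x=0$. Denote its universal cover by $\cM$ and its base point by $o$. The expectations of \cite{Dou,Bri5,Iri1} then take the following form.

\begin{Conjecture}
The central charge $Z_x$ comes from a holomorphic map $\cM\to\Stab(\cD)$.
\end{Conjecture}

Let us recall the earlier work. The analogue for surfaces, where $Z_x$ is linear in $x$, follows from Bridgeland \cite{Bri3}. For the group $\mu_3$ of scalars the conjecture is a theorem of Bayer-Macr\`i \cite[Theorem 4]{BM}, who use the explicit solutions of a Picard-Fuchs equation and the classification of stable sheaves on $\bP^2$. See \cite{Bri4,BDLP} for more on this case, and \cite{LPR} for local $\bP^1\times\bP^1$. On the Gromov-Witten side the analytic continuation is understood in type $A$ \cite{Zho}, in type $D$ \cite{Hu,BrM}, and for toric orbifolds \cite{CIJ}. For a general non-abelian $G$ we know of no closed formula for $Z_x$, so the direct verification of \cite{BM} is not available.

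We prove the conjecture for all groups.

\begin{Theorem}\label{thm:Main}
Let $G\subset SL(3,\bC)$ be any finite subgroup. Equivariant quantum multiplication by $H^2_{orb}(\cX)$ converges near $x=0$. There is a unique holomorphic map
$$\cM\to\Stab(\cD),\qquad x\mapsto\sigma_x,$$
such that $\sigma_x$ has central charge $Z_x$ and the objects of $\cA$ have phase $0$ for $\sigma_o$. Every $\sigma_x$ has the support property with respect to the full lattice $R(G)$.
\end{Theorem}

In particular no semistable object becomes massless in $\cM$. We do not determine $\cM$ explicitly, and we do not prove the CRC. The theorem applies to every path, off the root hyperplanes, along which the continuation in the CRC can be carried out.

The proof also gives monodromy. When $\mu_3\subset G$, put $S=[\bP(V)/(G/\mu_3)]$. Then $\cD$ is equivalent to the derived category $\cD_S$ of sheaves on the total space of $K_S$ supported on the zero section.

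\begin{Theorem}\label{thm:Line}
Suppose $\mu_3\subset G$. For $x$ in a dense open subset of $\cM$, the charge $Z_x=Z(x,0)$ belongs to a multivalued family $Z(x,c)$, defined in \S\ref{sec:Periods}, where $c$ ranges over the complement of a finite subset of $\bC$. The stability condition $\sigma_x$ continues along every path in this punctured line. Every loop acts by an autoequivalence, and a loop around $\infty$ acts as $\otimes K_S^{-1}$.
\end{Theorem}

We start, as Zhou does, from Tseng's formula \cite{Tse} and the work of Jarvis-Kimura \cite{JK}. Instead of evaluating the integrals, we read the Bernoulli polynomials in Tseng's formula as Stirling series. This gives a difference operator, and hence the punctured line through each $x$. The line through $o$ is hypergeometric and can be treated directly. Near $c=\infty$, stability conditions can be built for every $x$ from sheaves on orbifold surfaces. The main point is that the logarithm of the support constant is subharmonic. So the estimate near $c=\infty$ holds on the whole line, and we can move the line as far as we wish.

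\section{Quantum Central Charge of $[\bC^3/G]$}

In this section we prove convergence and derive the differential equations satisfied by $Z$.

\subsection{Definition of the central charge}

Let $A$ be the centre of $\bC[G]$. We write its elements as $f=\sum_g f_g\,g$, and put $\tr f=f_1$. The class sum $1_g$ is identified with the unit of the twisted sector of $g$. The characters of $A$ are $\varpi_\rho(f)=\sum_gf_g\chi_\rho(g)/\dim\rho$.

Let $\lambda$ be the equivariant parameter. Let $L(x)$ be the solution of
$$z\,\partial_\alpha L=L\circ(1_\alpha*_x),\qquad L(0)=\mathrm{id},$$
where $\alpha$ runs over the classes of age one. The Taylor coefficients of the entry $L_{hg}$ are polynomials in $\lambda$ and $1/z$, homogeneous of degree $\age g-\age h$. We have $L=\mathrm{id}+O(1/z)$ and $J=L1=1+x/z+O(z^{-2})$. Set $z=1$ and $\lambda=s$, and define $A$-valued functions
$$Y_g(x,s)=\sum_{[h]}\frac{L_{hg}}{\prod_j\Gamma(1+s-\theta_j(h))}\,1_h .$$
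For an $A$-valued function $f(s)$ put $\cor{f,S_\rho}=|G|^{-1}\sum_g\chi_\rho(g)f_g(0)$. Then (\ref{eqn:Z}) means $Z_x=\cor{Y_1,\cdot}$.

\subsection{A difference operator}

Put $\zeta=e^{2\pi i/3}$. Until \S\ref{sec:General} we assume that the scalar $\zeta$ lies in $G$.

For $g\in G$ and $k\in\bZ$ there is a unique unordered triple $b$ such that $e^{2\pi ib_j}$ are the eigenvalues of $g$, $\sum b_j=k$, and $\max b_j-\min b_j\leq1$. Define
$$e_{g,k}=\frac{1_g}{\prod_j\Gamma(1+s-b_j)},\qquad (Df)(s)=\zeta\, f(s-\tfrac13),$$
where $\zeta$ multiplies as an element of $A$. The operator $D$ is a shift operator in the sense of \cite{Iri2}. We have
\begin{equation}\label{eqn:e}
De_{g,k}=e_{\zeta g,k+1},\qquad e_{g,k+1}=(s-\min b_j)\,e_{g,k}.
\end{equation}
Stirling's formula gives $e_{g,k}\sim\Gamma(1+s)^{-3}s^k(1+O(1/s))1_g$. So we may regard $e_{g,k}$ as an element of $\cH=\Gamma(1+s)^{-3}A((1/s))$. For a formal variable $U\in A$ put
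$$\cT_U=\Gamma(1+s)^{-3}e^{sU}A[[1/s]],\qquad \Lambda=\mathrm{span}\{e_{g,k}:k\geq\age g\}.$$
The condition $k\geq\age g$ says that all $b_j\geq0$, so $\Lambda$ is stable under $s$ and $D$. Also $D\cT_U=s\cT_U$, and $3sD^{-1}$ acts on $\cT_U/s^{-1}\cT_U\cong A$ as $3\zeta^{-1}e^{U/3}$. Its eigenvalues are
$$u_\rho=\varpi_\rho(3\zeta^{-1}e^{U/3}).$$
Below, all these spaces are completed in the formal parameters.

\begin{lemma}\label{lm:Tseng}
The $Y_g$ form a $\bC[s]$-basis of $\Lambda$. There is a formal series $U(x)$ with $U(0)=0$ such that the $s^{-\age g}Y_g$ form a $\bC[[1/s]]$-basis of $\cT_{U(x)}$.
\end{lemma}

\begin{proof}
The first claim holds because $L$ is polynomial in $\lambda$ at each order in $x$. The columns of $L$ generate a tangent space to Givental's cone. By \cite{JK}, the tangent spaces to the cone of $BG$ are the spaces $e^{U/z}A[[z]]$. By \cite{Tse}, the cone of $\cX$ at $\lambda=1$ is obtained by multiplying the sector $g$ by
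$$\exp\sum_j\sum_{k\geq2}\frac{B_k(\theta_j(g))}{k(k-1)}z^{k-1}.$$
For $z=1/s$ this is the Stirling series of $s^{\age g}\prod_j\Gamma(1+s-\theta_j(g))$, up to a factor independent of $g$. The second claim follows by homogeneity.
\end{proof}

\subsection{A Frobenius manifold}

We now apply Barannikov's construction \cite{Bar}, with $D^{-1}$ as the spectral parameter. Put $v_{1_g}=e_{g,0}$, and define $v_a$ for $a\in A$ by linearity. Let $\sd$ multiply $1_g$ by $d_g=-3\min b_j\in[0,2]$, where $b$ is the triple of $(g,0)$. Then $d_1=0$, $d_{\zeta^{-1}}=1$ and $d_g+d_{\zeta g^{-1}}=2$. By (\ref{eqn:e}),
$$3s\,v_a+v_{\sd a}=3Dv_{\zeta^{-1}a}.$$
The span $\cH_-$ of the $e_{g,k}$ with $k\geq1$ is complementary to $\cT_U$. So there is a unique
$$I_a\in\cT_U\cap(v_a+\cH_-).$$
Write $I_1\equiv v_1+Dv_\tau$ modulo $D\cH_-$. Then $\tau=\zeta^{-1}U+O(U^2)$ is a formal coordinate system. The space $D\cT_U\cap\cH_-$ is spanned by the $DI_a$. Hence there are matrices $C_a(\tau)$ and $\cU(\tau)$ with
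\begin{equation}\label{eqn:I}
\partial_aI_b=DI_{C_ab},\qquad 3s\,I_b+I_{\sd b}=DI_{\cU b}.
\end{equation}

\begin{proposition}\label{prop:Frob}
The matrices $C_a$ and $\cU$ converge near $\tau=0$. There are holomorphic rank one projectors $\pi_\rho$ with
$$\cU=\sum u_\rho\pi_\rho,\qquad C_a=\sum(\partial_au_\rho)\pi_\rho,\qquad \mathrm{Trace}(\sd\pi_\rho)=1.$$
At $\tau=0$, $C_a$ is multiplication by $a$ in $A$.
\end{proposition}

\begin{proof}
The formulas for $\cU$ and $C_a$ are read off in $\cT_U/s^{-1}\cT_U$. Comparing coefficients of $D$ in (\ref{eqn:I}) gives $C_a1=a$ and $\cU1=3\zeta^{-1}+(1-\sd)\tau$. The last assertion follows.

To prove convergence we need a metric. Write $\tilde f=\Gamma(1+s)^3f$, and let $(f,h)$ be the coefficient of $s^2$ in $\tr\tilde f(s)\tilde h(-s)$. The identity $B_k(1-b)=(-1)^kB_k(b)$ gives
$$\tilde e_{g,k}(-s)=(-1)^k\,\Gamma(s)^{-3}\prod_j\Gamma(s+b_j)\,1_g$$
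as formal series. Take $b=(\frac13,\frac13,\frac13)$ and use the translation invariance of residues. This gives $(Df,h)=-(f,Dh)$. The same formula gives $\tilde e_{g,3}(s)\tilde e_{g^{-1},0}(-s)=s^3\,1_g1_{g^{-1}}$, so $(D^kv_a,v_b)=0$ for $k\geq3$. As $(s\cT_U,\cT_U)=0$, we obtain
$$(D^kI_a,I_b)=\delta_{k,2}\,\eta(a,b),\qquad\eta(a,b)=\tr(\zeta^2ab).$$
Differentiating the case $k=1$ shows that $C_a$ is self-adjoint for $\eta$. Since $\sd-1$ is skew-adjoint, $\sd\pi_\rho$ has trace one.

The compatibility conditions of (\ref{eqn:I}) now say that $(C,\eta)$ is a formal Frobenius manifold with flat unit and Euler field $\cU1$. It is semisimple at the origin. Cotti \cite{Cot} proved that every such formal Frobenius manifold converges, even if eigenvalues of $\cU$ coincide.
\end{proof}

By (\ref{eqn:I}) we have $\partial_aI_b=I_{(3s+\sd)\cU^{-1}C_ab}$. So $I_b$ is holomorphic near $\tau=0$ and entire in $s$.

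\begin{proposition}\label{prop:Conv}
There is a convergent series $\tau(x)$ with $Y_1(x)=I_1(\tau(x))$. The $Y_g$ and the operators $1_\alpha*_x$ converge near $x=0$.
\end{proposition}

\begin{proof}
The series $e^{sx_0}Y_1(x)$ lies in $\cT_{U(x)+x_0}\cap\Lambda$, and its identity component is $1$ at $s=0$. So it lies in $v_1+\cH_-$, and it equals $I_1(\tau(x_0,x))$ for some formal map $\tau(x_0,x)$. This map has linear part $\zeta^{-1}(x_0+x)$. It takes values in the span of the $1_{\zeta^{-1}g}$ with $\age g\leq1$, so it is an isomorphism onto that span. Its inverse is given by Taylor coefficients of $I_1$ at $s=0$, and therefore converges.

By Lemma \ref{lm:Tseng}, $Y_g=\sum_{0\leq k\leq\age g}s^kI_{a_k}$ for some $a_k(x)\in A$. The $a_k$ are determined by finitely many linear conditions. Namely, the sum lies in $\Lambda$, and it has the same coefficient of $s^je_{h,\age h}$ as $e_{g,\age g}$ whenever $j+\age h\leq\age g$. This system has holomorphic coefficients and a unique solution at $x=0$. So the $a_k$ converge.
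\end{proof}

\subsection{Periods}\label{sec:Periods}

The $Y_g$ continue to $\cM$. We do not know that the $I_a$ do, so we use a larger frame. Put
$$F_n=\Big\{\sum p_g(s)Y_g:\ p_g\in\bC[s],\ \deg p_g+\age g\leq n\Big\}.$$
The operators $s$, $D$ and $\partial_\alpha$ map $F_n$ to $F_{n+1}$. This holds near $o$ by Lemma \ref{lm:Tseng}, hence on $\cM$. By homogeneity $\det L=e^{s\varphi(x)}$ for some function $\varphi$. So the determinant of $D$ in the frame $Y_g$ is $e^{-\varphi/3}$ times its value at $o$. Looking at its leading coefficient in $s$, we see that $D:F_4/F_3\to F_5/F_4$ is invertible everywhere.

Let $\cV=D^{-4}F_4$ and $\cV'=D^{-4}F_3$. These are trivial bundles on $\cM$, with $Y_1\in\cV$ and $D\cV'\subset\cV$. On their constant sections we can write
$$3s=DM-M',\qquad\partial_\alpha=DM_\alpha+M'_\alpha,$$
where the four matrices are holomorphic and $M$, $M_\alpha$ vanish on $\cV'$. On $\cV/\cV'$ the map $M$ is invertible, and we call its eigenvalues $u_\rho(x)$. Near $o$, $M$ and $M_\alpha$ induce $\cU$ and $C_{\partial_\alpha\tau}$ on this quotient.

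For $E\in R(G)$ and $f\in\cV$ define the period $P_f(E)(x,c)=\cor{e^{cD}f,E}$, and put $Z(x,c)=P_{Y_1}$. Since $3s\,e^{cD}=e^{cD}(3s+cD)$, we have
\begin{equation}\label{eqn:P}
\begin{gathered}
\partial_cP_f=P_{Df}\quad(f\in\cV'),\qquad(\partial_cP)_{(M+c)f}=P_{M'f},\\
\partial_\alpha P_f=(\partial_cP)_{M_\alpha f}+P_{M'_\alpha f}.
\end{gathered}
\end{equation}
This linear system is regular for $c$ in
$$\bC_x=\bC\setminus\{-u_\rho(x)\}_\rho ,$$
and $0\in\bC_x$. So the vector $P(E)\in\cV^*$ converges for small $c$ and continues along all paths in $\bigcup_x\bC_x$.

Near $o$ there is a smaller system. There $e^{cD}I_a(\tau)=I_a(\tau+c1)$, and the covector $I(E):a\mapsto\cor{e^{cD}I_a,E}$ satisfies
\begin{equation}\label{eqn:Log}
dI(E)=I(E)\circ\sum_\rho\sd\pi_\rho\;d\log(u_\rho+c).
\end{equation}
This is a form of Dubrovin's second structure connection, which was related to stability conditions on local $\bP^2$ in \cite{Bri4}. The $I(S_\rho)$ are a basis of solutions, as one sees at $\tau=0$, $c=0$. The bundle $\cV$ contains the $I_a$ and lies in the span of the $D^{-k}I_a$, $0\leq k\leq4$. By (\ref{eqn:I}),
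$$\cor{D^{-k}I_{(k+\sd)a},E}=\cor{D^{1-k}I_{\cU a},E},$$
and $k+\sd$ is invertible for $k\geq1$. So for $x$ near $o$, the vectors $P(E)$ and $I(E)$ are linear functions of each other, with coefficients holomorphic in $x$ and polynomial in $c$.

Finally,
\begin{equation}\label{eqn:Const}
Z(x,c)(\pt)=1,\qquad Z(x,c)(\beta)=Z_x(\beta)\quad\text{for every root }\beta,
\end{equation}
where $\pt$ is the class of the regular representation. Indeed the characters of these classes are supported on elements $g$ with an eigenvalue $1$. For such $g$ the $g$-component of any element of $D\Lambda$ vanishes at $s=0$, because some $b_j$ is a positive integer.

\section{Holomorphic Families of Stability Conditions}

In this section we prove the maximum principle. All stability conditions have the support property with respect to a given lattice, which is $R(G)$ unless we say otherwise. For $\sigma$ with central charge $Z$, and a linear map $W$ from the lattice to a normed space, put
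$$\|W\|_\sigma=\sup\{|W(E)|/|Z(E)|:\ E\text{ is $\sigma$-semistable}\}.$$
Then $|W(E)|\leq\|W\|_\sigma\,m_\sigma(E)$ for all $E$, where $m_\sigma$ is the mass. Lifts of paths of central charges are unique \cite{Bri1}. Replacing $Z$ by $-Z$ only shifts the phases, and we do so freely.

\subsection{Deformation and induction}

\begin{lemma}\label{lm:Def}
For $\epsilon<1$, the ball $\|Z'-Z\|_\sigma\leq\epsilon$ lifts to stability conditions, and masses change on it by a factor bounded in terms of $\epsilon$. If the values of $Z'/Z$ on $\sigma$-stable objects lie in a compact subset of the open right half-plane, the segment from $Z$ to $Z'$ lifts, with a bound depending only on that subset.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.2]{Bay}. If a quadratic form is non-negative on semistable objects, then any path of charges on whose kernels it is negative definite lifts, and the form remains non-negative on semistable objects. For the segment to $Z'$ take $\epsilon_1^2|Z|^2-|Z'-Z|^2-\delta\|\cdot\|^2$, with $\epsilon<\epsilon_1<1$ and $\delta$ small. The velocity of the segment then has norm at most $\epsilon_1/(1-\epsilon_1)$, which bounds the logarithmic derivative of every mass. For the second claim, first multiply $Z'$ by a small positive number.
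\end{proof}

We also use induction \cite{Pol,MMS}. A stability condition invariant under a finite group induces one on the category of equivariant objects. An equivariant object is semistable exactly when the underlying object is, and the construction is continuous.

\subsection{A maximum principle}

\begin{lemma}\label{lm:Max}
Let $\sigma_c$ and $W_c$ depend holomorphically on a complex variable $c$. Then $\log\|W_c\|_{\sigma_c}$ is subharmonic.
\end{lemma}

\begin{proof}
The norm is continuous in $c$, because masses vary continuously, uniformly in the object. Fix a closed disc, a polynomial $f(c)$ and $\epsilon>0$. On pairs $(c,E)$ with $E$ semistable for $\sigma_c$ consider
$$\Psi(c,E)=|e^{f(c)}|\,|W_c(E)|\,|Z_c(E)|^{-1-\epsilon}.$$
We may assume that its supremum is positive. By the support property only finitely many classes come close to it. Take a maximizing sequence $(c_n,E_n)$ of constant class, with $c_n\to c_0$. The Harder-Narasimhan factors of $E_n$ at $c_0$ lie in finitely many classes, and the differences of their phases tend to zero. So $E_n$ is semistable at $c_0$ for large $n$. Thus the supremum is attained, and the set of $c$ where it is attained is closed.

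Let $(c_0,E)$ be a maximum. Then $E$ is stable. Otherwise some Jordan-H\"older factor would have at least the same ratio $|W|/|Z|$ and a smaller $|Z|$. Hence $E$ is stable for $c$ near $c_0$. If $c_0$ is interior, the subharmonic function $\log\Psi(c,E)$ has a local maximum there, so it is constant nearby. It follows that the supremum is attained on the boundary circle.

Now let $\epsilon\to0$. Since $|Z_c(E)|$ is bounded below, the function $|e^f|\,\|W_c\|_{\sigma_c}$ attains its maximum on the boundary. This holds for every $f$ and every disc, which proves the lemma.
\end{proof}

\section{The Line Through the Orbifold Point}

In this section we construct stability conditions on $\bC_o$, and then on nearby lines.

\subsection{Analytic continuation}

Let $\hat G=G\cdot\bC^*$ act on $V\times\bC$, by $\det^{-1}$ on the second factor. Both $\cX$ and the total space of $K_S$ are open in the quotient stack. For $w\in\bZ$, consider the representations of $\hat G$ on which the scalars act with weight $w-1$, $w$ or $w+1$. The subcategory they generate restricts isomorphically to both open sets \cite{HL}. This gives equivalences $\Phi_w:\cD\to\cD_S$. If $\hat\rho$ extends $\rho$ with weight $w-1$, then $\Phi_w(S_\rho)=\cO_S\otimes\hat\rho$. Put
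$$\Omega_w=\{|\arg c+2\pi w/3|<\pi/3\}.$$
The three punctures $-u_\rho(o)$ lie on the boundary rays of these sectors, at $|c|=3$.

\begin{proposition}\label{prop:MB}
Let $f=e_{g,k}$. The function $\cor{e^{cD}f,E}$ continues along $\Omega_w$. For $|c|>3$ it equals $P^\infty_f(\Phi_wE)$, where $P_f^\infty$ is a function of $\log c$ independent of $w$, and
$$P^\infty_f(F)(e^{2\pi i}c)=P^\infty_f(F\otimes K_S^{-1})(c).$$
If $f\in\Lambda$ then $P_f^\infty=O(\log^2|c|)$ for bounded $\arg c$. At $\tau=0$, as $c\to-u_\rho$ radially from outside, $I(S_\rho)/(u_\rho+c)$ tends to a nonzero multiple of $\varpi_\rho$.
\end{proposition}

\begin{proof}
We use Mellin-Barnes integrals as in \cite{BH,CIJ}. Keep $s$ generic at first. Let $\hat E$ be the lift of $E$ to the subcategory above, made equivariant for an extra scaling of $V$. Let $\chi(y)$ be its character at $ge^{2\pi iy}\in\hat G$ and the extra scaling $e^{-2\pi is}$. Consider
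$$\int\Gamma(-3y)\prod_j\Gamma(b_j-s+y)\;c^{3y}\chi(y)\,dy$$
along a vertical contour separating the two series of poles. The restriction on the weights makes it converge on $\Omega_w$.

For $|c|<3$ we close the contour to the right. At $y=n/3$ and for $E=S_\rho$ we have
$$\chi(y)=\chi_\rho(g\zeta^n)\prod_j(1-e^{-2\pi i(b_j-s+y)}).$$
By the reflection formula the residues add up to
$$\sum_n\frac{c^n}{n!}\frac{\chi_\rho(g\zeta^n)}{\prod_j\Gamma(1+s-b_j-n/3)},$$
up to a factor depending only on $k$ and $s$. This is the series for $e^{cD}f$.

For $|c|>3$ we close to the left. The Koszul class of $0\times\bC$ cancels the poles there, so the result depends only on $\Phi_wE$. This class can be represented by a multiple of $1-\det$, whose character $1-e^{6\pi iy}$ cancels the poles of $\Gamma(-3y)$. We may then put $s=0$. For $\hat\rho$ of weight $m$ we find that $P^\infty_f(\cO_S\otimes\hat\rho)$ is
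\begin{equation}\label{eqn:Res}
\dim\rho\cdot\varpi_\rho(1_g)\sum\mathrm{Res}\;\frac{\prod_j\Gamma(b_j+y)}{\Gamma(1+3y)}\big(e^{\pi i+2\pi im/3}c\big)^{3y},
\end{equation}
up to a constant depending only on $k$ and $|G|$. This gives the periodicity. If all $b_j\geq0$, the poles have $y\leq0$ and order at most three, which gives the growth.

For $k=0$ the quotient of Gamma functions is $\mathrm{const}\cdot3^{-3y}y^{-2}(1+O(1/y))$, with a constant independent of $g$. On the outer ray, (\ref{eqn:Res}) is an inverse Laplace transform. So it is asymptotic to a nonzero multiple of $\varpi_\rho(1_g)\log(|c|/3)$ as $|c|\to3$.
\end{proof}

Fix a puncture $c_0$ of $\bC_o$. Call $\rho$ {\em light} if $u_\rho(o)+c_0=0$, and {\em heavy} otherwise.

\begin{lemma}\label{lm:Local}
Near $(\tau,c)=(0,c_0)$, and for light $\rho$, the covector $I(S_\rho)/(u_\rho+c)$ is holomorphic and nonzero on $1\in A$. For any $E$ there are constants $m_\rho(E)$ such that
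$$I(E)-\sum_{\rho\ \mathrm{light}}m_\rho(E)\,I(S_\rho)\log(u_\rho+c)$$
is holomorphic.
\end{lemma}

\begin{proof}
The system (\ref{eqn:Log}) has logarithmic poles on a normal crossing divisor. Its residues $\sd\pi_\rho$ commute at the crossing point. They are distinct idempotents of rank one, so their pairwise products vanish. By the normal form of such systems, there are holomorphic solutions $\phi_\rho=(u_\rho+c)(\varpi_\rho+\cdots)$, and every solution is holomorphic up to a combination of the $\phi_\rho\log(u_\rho+c)$. A solution which is $o(c-c_0)$ on a ray in the line $\tau=0$ is zero. So Proposition \ref{prop:MB} shows that $I(S_\rho)$ is a nonzero multiple of $\phi_\rho$.
\end{proof}

\subsection{Stability conditions on $\bC_o$}

Call a stability condition on $\cD_S$ {\em geometric} if all simple sheaves of dimension zero are stable of the same phase. The next result is essentially \cite[Theorem 4]{BM}. We give a proof, since we need this precise form.

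\begin{proposition}\label{prop:Seed}
The charge $Z(o,c)$ lifts along all paths in $\bC_o$. Near the three segments joining $0$ to the punctures, the objects with phases in $(-\frac12,\frac12]$ form the heart $\cA$. On $\Omega_w$ the lift becomes geometric under $\Phi_w$. Each loop acts by an autoequivalence which induces the monodromy of the periods.
\end{proposition}

\begin{proof}
Only scalar elements contribute to $Z(o,c)$. So it suffices to construct the family for $\mu_3$ and then to induce. The induced masses are comparable to those at $c=0$, which gives the support property for $R(G)$. The last assertion follows from Proposition \ref{prop:MB}, with the autoequivalences $\Phi_w^{-1}\Phi_{w+1}$.

Let $G=\mu_3$. By symmetry we take $w=1$. The simple objects are then $S_0=\cO$, $S_1=\Omega^1(1)[1]$ and $S_2=\cO(-1)[2]$, with charges
$$z_k(c)=\tfrac13h(\zeta^kc),\qquad h(c)=\sum_n\frac{c^n}{n!\,\Gamma(1-n/3)^3},\qquad z_0+z_1+z_2=1.$$
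We claim that on $\Omega_1$
\begin{equation}\label{eqn:Ineq}
\im z_0<0<\im z_2,\qquad\re z_0<\tfrac12,\qquad\re z_2<\tfrac12 .
\end{equation}

Consider the boundary ray $c=-r$. The derivative $h'$ solves the hypergeometric equation with parameters $(\frac13,\frac13;\frac23)$ in $-c^3/27$. By Lemma \ref{lm:Local} it is holomorphic at $c=-3$. So it is a positive multiple of the positive function ${}_2F_1(\frac13,\frac13;1;1-r^3/27)$. Hence $z_0$ is real and decreases from $\frac13$, and it vanishes at $r=3$. For $r\leq3$ we have $z_1=\bar z_2$, so $\re z_2=(1-z_0)/2$. For $r\geq3$, formula (\ref{eqn:Res}) shows that $\re(z_2-z_0)$ is constant, so $\re z_2=\frac12+z_0$.

The ratio $\psi=z_2'/z_0'$ has nonzero derivative for $r\neq3$. On $[0,3)$ it starts at $\zeta^2$ and moves down the line $\re\psi=-\frac12$. It has a logarithmic singularity at $r=3$. On $(3,\infty)$ it moves along $\re\psi=1$ from $1-i\infty$ to $1$. So $\im\psi<0$, and $\im z_2>0$ for $r>0$. On the other boundary ray the roles of $z_0$ and $\bar z_2$ are exchanged. The Phragm\'en-Lindel\"of principle now gives (\ref{eqn:Ineq}).

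We use \cite[Theorem 2.5]{BM} in the following form. Write $r,d$ for rank and degree. Suppose a charge takes the value $-1$ on points, and its imaginary part is a positive multiple of $d-\mu r$. Suppose also that its real part is at least $\epsilon r$, for some $\epsilon>0$, on slope-stable sheaves with slope near $\mu$. Then it has a geometric lift, unique up to shift, and these lifts form an open set. In our case
$$-Z(E)=-\chi(E(-1))-(d+r)z_0+d\,z_2,$$
and $-1<\mu<0$ by (\ref{eqn:Ineq}). A stable sheaf with slope in $(-1,0)$ has $\chi(E)\leq0$ and $\chi(E(-2))\leq0$. This says that $-\chi(E(-1))\geq\max(d+r,-d)$. So (\ref{eqn:Ineq}) gives the required inequality. On the outer part of the ray $c=-r$ we have $\mu=0$ and $-Z(\cO)>0$, and the Bogomolov inequality suffices.

Near the inner segments all $\re z_k$ are positive, so $\cA$ defines a lift. The sheaf of a point has composition factors $S_0,S_1,S_2$, in this order. By (\ref{eqn:Ineq}) it is stable on $\Omega_1$, so the two lifts agree there.
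\end{proof}

\subsection{Nearby lines}

When $x$ moves, the punctures split. For a lift $\sigma$ of $Z(x,c)$ put
$$\nu(x,c)=\|P(x,c)\|_\sigma .$$
If loops act by autoequivalences inducing the monodromy of $P$, then $\nu$ is single-valued in $c$.

\begin{proposition}\label{prop:Start}
The family of Proposition \ref{prop:Seed} continues along all paths in a neighbourhood of $(\tau,c)=(0,c_0)$ which avoid the divisors $u_\rho+c=0$. Loops act by autoequivalences inducing the monodromy of the periods, and $\nu$ is bounded.
\end{proposition}

\begin{proof}
The light $\rho$ have the same character on $\mu_3$. Since $\mathrm{Ext}^k(S_\rho,S_{\rho'})=\mathrm{Hom}_G(\rho,\rho'\otimes\Lambda^kV)$, the light $S_\rho$ are spherical and mutually orthogonal. By Lemma \ref{lm:Local}, their charges are small and nonzero. The charges of the heavy simples are close to limits with positive real part.

Whenever $Z(S_\rho)$ crosses the imaginary axis, we tilt the heart at the relevant shift of $S_\rho$. These tilts commute. They give hearts of finite length, and two successive tilts give the image of the heart under the spherical twist \cite{KQ}. The classes of the heavy simples change only by light classes. So we obtain a lift wherever the arguments of the $u_\rho+c$ lie in a fixed bounded range, provided the neighbourhood is small. One turn around $u_\rho+c=0$ replaces $\cA$ by $\Tw_\rho\cA$, where $\Tw_\rho$ is the twist or its inverse.

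On the line $\tau=0$, one turn around $c_0$ acts by an autoequivalence $\Phi$ inducing the monodromy. Hence $\Phi\cA=\prod\Tw_\rho\cA$. Both functors fix the light classes and are the identity modulo them. Comparing simple objects, we see that they agree on $R(G)$. By Lemma \ref{lm:Local} the monodromy around $u_\rho+c=0$ adds only multiples of $[S_\rho]$, so it is induced by $\Tw_\rho$. The lift therefore extends periodically.

It remains to bound $\nu$ on the finitely many hearts used above. For $E=S_\rho$ light, this follows from Lemma \ref{lm:Local}. Any other stable object $E$ is indecomposable, and there are no extensions between light simples. So the number of its light factors is at most a constant times the number of its heavy factors. Hence $|P(E)|\leq C\|[E]\|\leq C'|Z(E)|$.
\end{proof}

\section{Stability Conditions at Large Volume}

In this section we lift $Z(x,c)$ for large $|c|$ and all $x\in\cM$. Related constructions on surfaces with ADE points are in \cite{LR,Cho}. We need them on the canonical bundle, with bounds uniform in the volume.

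\subsection{Classes and charges}\label{sec:Classes}

Let $p\in S$ be the point given by a line $\ell$. Its stabilizer $G_p$ acts linearly on a chart $\bC^2$, and the subgroup of determinant one is $G_\ell$. Let $Y_p$ be the minimal resolution of $\bC^2/G_\ell$. Replace $[\bC^2/G_p]$ by $[Y_p/(G_p/G_\ell)]$ at the finitely many $p$ with $G_\ell\neq1$, and call the result $\tilde S$. Under $\Phi_w$, a root $\Ind\alpha$ becomes the class of $\cO_p\otimes\Ind_{G_\ell}^{G_p}\alpha$. One checks this by pairing with the bundles $\cO\otimes\hat\rho$.

Let $\vartheta$ be a generic $G_p$-invariant King parameter at each $p$. Then $Y_p$ is the moduli space of $\vartheta$-stable $G_\ell$-constellations. The universal families give an equivalence $\Psi_\vartheta:\cD_{\tilde S}\to\cD_S$ \cite{BKR}. It commutes with $\otimes K$ and is the identity away from the points $p$. Changing the chamber of $\vartheta$ changes the identification of root systems by the corresponding element of the Weyl group \cite{SY}.

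Let $\Sigma$ be $S$ or $\tilde S$, and let $H=c_1(K_\Sigma^{-1})$. Let $N$ be the logarithm of the unipotent part of $\otimes K^{-1}$ on the Grothendieck group. Let $R'$ be the projection of that group to the generalized $1$-eigenspace of $\otimes K$. By the orbifold Chern character, $R'$ has coordinates
$$r=\mathrm{rank},\qquad d=H\cdot c_1,\qquad q=\textstyle\int\ch_2,\qquad\gamma .$$
On $S$, the vector $\gamma$ consists of the traces of the nontrivial elements of the $G_\ell$ on the derived fibres. On $\tilde S$, it consists of the degrees of $c_1$ on the exceptional curves.

Consider functionals $\xi=-q+y(\gamma)+ad+br$ on $R'$, with $y$ linear, and put
$$Z_{\xi,t}=\xi\circ e^{-tN},\qquad T=\im t,\qquad\|E\|_t=T^2|r|+T|d|+|q|+|\gamma|.$$
A {\em large volume family} is a continuous lift $\sigma_{\xi,t}$ of $Z_{\xi,t}$, with respect to $R'$, defined for $T\geq T_0$. We require that $\sigma_{\xi,t+1}=\sigma_{\xi,t}\otimes K^{-1}$, and that
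\begin{equation}\label{eqn:Bound}
\|E\|_t\leq C\,|Z_{\xi,t}(E)|\qquad\text{for $E$ semistable and }|\re t|\leq1 .
\end{equation}
Here $T_0$ and $C$ are locally uniform in $\xi$.

We shall use the following remark. By (\ref{eqn:Bound}), a semistable object of bounded charge has $r=d=0$ once $T$ is large. Suppose that along a path, $\im Z$ changes on $\{r=d=0\}$ only by positive scalars. Then a stable object of phase $1$ and bounded class with $r=d=0$ remains stable. Indeed, its factors on a first wall would have phase $1$ on both sides of that wall.

\subsection{Geometric stability conditions}

\begin{lemma}\label{lm:Geom}
Consider the following two sets of functionals $\xi$.
\begin{enumerate}
\item[(a)] $\Sigma=S$, $y$ is real, and $\xi<0$ on all simple sheaves of dimension zero.
\item[(b)] $\Sigma=\tilde S$, and $\im\xi>0$ on all exceptional curves.
\end{enumerate}
On each set there is a large volume family of geometric stability conditions in which points have phase $1$. Each member is the only such stability condition with its central charge. In case {\rm(a)}, every stable object other than a shifted simple sheaf of dimension zero satisfies $T|\gamma|\leq C|Z|$.
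\end{lemma}

\begin{proof}
In case (b) regard $y$ as a complex exceptional divisor, and put $B+i\omega=(t+a)H+y$. In case (a) put $B+i\omega=(t+a)H$, and replace $\ch_2$ by $q-y(\gamma)$. For large $T$ the class $\omega$ is ample, and $Z_{\xi,t}$ differs from
$$Z=-\ch_2^B+\tfrac12\omega^2r+i\,\omega\cdot\ch_1^B$$
by a bounded multiple of $r$. By Lemma \ref{lm:Def} and the remark above, it suffices to construct the family for $Z$.

In case (a) put $\kappa=T^2$ and $\gamma'=\gamma$. In case (b) put $\kappa=1$, and let $\gamma'$ be the part of $\ch_1^B$ orthogonal to $\omega$. For small $\delta>0$ define
\begin{align*}
Q&=(\im Z)^2+2\omega^2r\re Z-\tfrac12(\omega^2)^2r^2-\delta\kappa|\gamma'|^2\\
&=(\omega\cdot\ch_1^B)^2-2\omega^2r\ch_2^B+\tfrac12(\omega^2)^2r^2-\delta\kappa|\gamma'|^2 .
\end{align*}
It is negative definite on the kernel of $Z+mr$ for every $m\geq0$. We check that $Q\geq0$ on pure sheaves of dimension one and on slope-semistable sheaves of dimension two.

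A slope-stable sheaf $E$ of dimension two is an $\cO_\Sigma$-module, since $K\cdot\omega<0$. The Bogomolov inequality holds on $\Sigma$, by pulling back to a finite flat cover by a smooth projective surface \cite{KV}. In case (b), it gives $Q(E)\geq0$ together with the Hodge index theorem. In dimension one we use that $\omega\cdot c_1$ bounds the norm of the effective class $c_1$.

In case (a) let $F=E^{\vee\vee}$, and let $l$ be the length of $F/E$. Then $|\gamma(F)|\leq Cr$. The modified $\ch_2$ of $F/E$ is at least a positive multiple of $l$. Also $|\gamma(F/E)|^2\leq Crl$, because the quotient $F/E$ defines a point of a Nakajima quiver variety for $G_\ell$, whose dimension must be non-negative \cite{Nak}. The Bogomolov inequality for $F$ now gives
$$c_1^2-2r\ch_2\geq\delta'|\gamma|^2-Cr^2$$
for $E$. So $Q(E)\geq0$ for large $T$. A pure sheaf of dimension one is filtered by pure $\cO_S$-modules. Near $p$, each of these has a two-term free resolution whose ranks are at most its multiplicity. So $|\gamma|\leq Cd$, and again $Q\geq0$. In both cases semistable sheaves follow from stable ones, since $Q/r$ is concave on classes of fixed slope and positive rank.

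We can now run the usual construction \cite{Bri2,BM}. For rational $\omega$ and $B$, tilt the category of sheaves at the slope $\omega\cdot B$. The resulting heart is Noetherian and $\im Z$ is discrete. The inequality just proved shows that $Z+mr$ is a stability function for all $m\geq0$. Its stable objects of phase $1$ are the simple sheaves of dimension zero and shifts of slope-stable sheaves.

For stable objects with $\im Z>0$ we prove $Q\geq0$ by induction on $\im Z$, letting $m$ increase, as in \cite[Theorem 3.5]{BMS}. At a wall the factors have smaller positive $\im Z$, and $Q\geq0$ passes from them to their sum. An object which is stable for all large $m$ is a pure sheaf of dimension one, a slope-semistable sheaf, or a shifted derived dual of a slope-semistable sheaf. The last case is covered by the estimate above with $B$ and $y$ dualized. So $Q\geq0$ on all stable objects, except possibly the simple sheaves in case (a). This gives (\ref{eqn:Bound}) and the last assertion.

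The constants are uniform, so Lemma \ref{lm:Def} extends the family to real $\omega$ and $B$. Points stay stable. In case (a) this is the remark above. In case (b), a factor with $r=d=0$ and $\im Z=0$ has $\gamma=0$, because $Q\geq0$ persists under small deformations.

For uniqueness we follow \cite[Lemma 10.1]{Bri2}. Let $E$ be stable with phase in $(0,1]$, and not a simple sheaf. By Serre duality, $\mathrm{Ext}^i$ from $E$ to a simple sheaf vanishes unless $0\leq i\leq2$. In phase $1$ it also vanishes for $i=0$. So $E$ is locally a complex of bundles in degrees $[-2,0]$, supported on a divisor. It has cohomology only in degrees $-1$ and $0$, and $H^{-1}(E)$ is pure of dimension two. In phase $1$ we have $H^0(E)=0$. The heart is therefore a tilt of the category of sheaves, and it contains all sheaves of dimension at most one. The torsion pair is determined by the sign of $\im Z$. Uniqueness implies continuity and periodicity.
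\end{proof}

\subsection{Crossing the walls}

Call $\xi$ {\em regular} if it vanishes on no root.

\begin{proposition}\label{prop:Walls}
The family of Lemma \ref{lm:Geom}(a) continues, as a large volume family, along every path of regular $\xi$.
\end{proposition}

\begin{proof}
{\em Step 1.} Let $\mathfrak A$ be the convex set of $\xi$ with $\re\xi<0$ on the simple sheaves of dimension zero on $S$. For $\xi\in\mathfrak A$ put $\vartheta=\im y$ and $\xi'=\xi-i\vartheta$. Then $\xi'$ is of type (a). On its stable objects the ratio $Z_{\xi,t}/Z_{\xi',t}$ is bounded. Its real part is $1$ for simple sheaves and $1+O(1/T)$ for the others. So Lemma \ref{lm:Def} extends the family over $\mathfrak A$.

Suppose that $\vartheta$ vanishes on no root. The images under $\Psi_\vartheta$ of the simple sheaves of dimension zero are King-stable. So they are stable of phase $1$ at $\xi'+i\epsilon\vartheta$ for small $\epsilon>0$. By the remark in \S\ref{sec:Classes}, they remain stable up to $\epsilon=1$. Hence $\Psi_\vartheta^{-1}\sigma_{\xi,t}$ is geometric. Its heart contains the structure sheaves of the exceptional curves, so $\xi$ is of type (b). By uniqueness, the family is the one given by Lemma \ref{lm:Geom}(b).

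{\em Step 2.} Conversely, let $\xi$ be of type (b), and suppose $\re\xi$ vanishes on no root. Twisting by exceptional divisors acts on root systems by the translations of the affine Weyl group. This group acts simply transitively on alcoves. So some composite of such a twist with some $\Psi_\vartheta$ carries $\xi$ into $\mathfrak A$. The choice is unique, hence $G_p$-invariant. The imaginary part of the image lies in the chamber of $\vartheta$. By Step 1 this equivalence identifies the two families near $\xi$.

We can therefore pass back and forth between the two descriptions. The equivalences used change $\|\cdot\|_t$ by bounded factors. So the family continues along all paths avoiding the set $\Delta$ where $\re\xi$ and $\im\xi$ each vanish on some root. This set is a locally finite union of real affine subspaces of codimension two.

{\em Step 3.} Let $\xi_0\in\Delta$ be regular. Let $u=\im y_0$, and let $v$ be a real functional of $\gamma$ vanishing on no root. Consider small discs
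$$\xi_\epsilon(a)=\xi_0+au+i(\epsilon-a^2)v,\qquad|a|\leq a_0,\quad0\leq\epsilon\leq\epsilon_0 .$$
If a root $\beta$ has $\re\xi_0(\beta)=0$, then $u(\beta)\neq0$, so $\re\xi_\epsilon(a)(\beta)\neq0$ when $\re a\neq0$. If $\im\xi_0(\beta)=0$ and $\re a=0$, then $\im\xi_\epsilon(a)(\beta)=(\epsilon+|a|^2)v(\beta)$. So the discs meet $\Delta$ only at $\epsilon=a=0$.

By Step 2 the family exists on the disc $\epsilon=\epsilon_0$ and on all the boundary circles, with uniform $T_0$ and $C$. Fix $t$ and decrease $\epsilon$. Lemma \ref{lm:Max} gives (\ref{eqn:Bound}) inside each disc with the same $C$. So Lemma \ref{lm:Def} carries the family to $\epsilon=0$, and then to a neighbourhood of $\xi_0$ independent of $t$. This applies to every branch near $\xi_0$. Thus the family has no local monodromy around $\Delta$ and extends across it.
\end{proof}

\subsection{The exact central charge}

We identify $\cD$ with $\cD_S$ by $\Phi_0$, and use the branch of $Z$ near $c=\infty$ obtained along $\Omega_0$.

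\begin{proposition}\label{prop:Large}
The charge $Z(x,c)$ has a lift for $|c|\geq R$, where $R$ is locally uniform in $x\in\cM$. It is continuous in $(x,\log c)$, and $c\mapsto e^{2\pi i}c$ acts on it by $\otimes K_S^{\pm1}$, inducing the monodromy of $P$. At $x=o$ it is the family of Proposition \ref{prop:Seed}.
\end{proposition}

\begin{proof}
Put $t=\frac i{2\pi}\log c$. Proposition \ref{prop:MB} determines the monodromy at $\infty$, first at $o$ and hence on $\cM$. It shows that $-Z(x,c)\circ e^{tN}$ is a Laurent series in $c^{1/m}$ for some $m$, with coefficients holomorphic on $\cM$. The Taylor coefficients of $Y_1$ at $o$ lie in $\Lambda$. So the coefficients of the positive powers vanish to all orders at $o$, and hence identically. The constant term $\xi(x)$ is invariant under the semisimple part of $\otimes K$, so it factors through $R'$. Thus
\begin{equation}\label{eqn:Orbit}
-Z(x,c)=Z_{\xi(x),t}+O(T^2e^{-2\pi T/m})\qquad(|\re t|\leq1).
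\end{equation}
By (\ref{eqn:Const}), $\xi(x)(\pt)=-1$ and $\xi(x)$ is regular. Also $\xi(o)$ has $y=0$. Since $\cM$ is simply connected, Proposition \ref{prop:Walls} gives a family $\sigma_{\xi(x),t}$ over $\cM$.

At $x=o$ and large $|c|$, the charge $-Z$ is itself of type (a). So the family of Proposition \ref{prop:Seed} belongs to that of Lemma \ref{lm:Geom}(a), by uniqueness. In particular one member of the latter has the support property for $R(G)$. By (\ref{eqn:Bound}), the derivative of $Z_{\xi,t}$ has norm $O(1/T)$ in the direction of $t$, and $O(1)$ in the directions of $\xi$. Masses therefore change at most polynomially in $T$, and
$$\|[E]\|\leq C\,T^C\,m_{\sigma_{\xi(x),t}}(E).$$
So the error in (\ref{eqn:Orbit}) tends to zero in the norm of $\sigma_{\xi(x),t}$. Lemma \ref{lm:Def} gives the lift, and its uniqueness gives the other assertions.
\end{proof}

\section{$\Pi$-Stability Conjecture for $[\bC^3/G]$}

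In this section we combine the preceding results to prove both theorems.

\subsection{An a priori estimate}

A germ at $c=0$ of a lift of $Z(x,\cdot)$ is called {\em good} if it has the following properties.
\begin{enumerate}
\item It continues along all paths in $\bC_x$, and loops act by autoequivalences inducing the monodromy of $P$.
\item One of its branches near $\infty$ is the family of Proposition \ref{prop:Large}.
\item The function $\nu(x,\cdot)$ is bounded near the finite punctures.
\end{enumerate}
For $x$ near $o$, the germ with heart $\cA$ is good. Indeed, on small discs about the three punctures of $\bC_o$ we use Proposition \ref{prop:Start}. For $|c|\geq R$ we use Proposition \ref{prop:Large}. On the remaining compact region we deform the family of Proposition \ref{prop:Seed} by Lemma \ref{lm:Def}. These lifts agree on overlaps by uniqueness.

\begin{lemma}\label{lm:Apriori}
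For each compact subset of $\cM$ there are $R$ and $C$ with the following property. Every good germ over a point $x$ of this subset satisfies $\nu(x,c)\leq C$ for $|c|\leq R$.
\end{lemma}

\begin{proof}
Take $R$ as in Proposition \ref{prop:Large}. By (1) and Lemma \ref{lm:Max}, $\log\nu$ is a single-valued subharmonic function on $\bC_x$. By (3) the punctures are removable, so its maximum on the disc is attained on $|c|=R$. By (2) its values there are those of a fixed continuous function of $(x,c)$.
\end{proof}

\subsection{Moving the line}

Let $\cM^\circ\subset\cM$ be the set where the number of distinct $u_\rho(x)$ is maximal. It is the complement of a proper analytic subset. Call the distinct eigenvalues $u_i$. On $\cV/\cV'$ we have
\begin{equation}\label{eqn:Diag}
M=\sum u_i\Pi_i,\qquad M_\alpha=\sum(\partial_\alpha u_i)\Pi_i,
\end{equation}
where $\Pi_i$ are the spectral projectors. This holds near $o$ by Proposition \ref{prop:Frob}, and hence on the connected set $\cM^\circ$.

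\begin{proposition}\label{prop:Move}
A good germ continues along every path in $\cM^\circ$, and remains good.
\end{proposition}

\begin{proof}
Let $x(\epsilon)$, $0\leq\epsilon\leq1$, be a smooth path, and take $R$ as in Lemma \ref{lm:Apriori}. Choose a smooth function $a(\epsilon,c)$ which equals $-\dot u_i$ near $c=-u_i$, and vanishes near $c=0$ and for $|c|\geq R$. The flow $\dot c=a$ identifies the lines $\bC_{x(\epsilon)}$ with one another. By (\ref{eqn:Diag}), the operator
$$(M+c)^{-1}\Big(\sum_\alpha\dot x_\alpha M_\alpha+a\Big)=\sum_i\frac{\dot u_i+a}{u_i+c}\,\Pi_i$$
on $\cV/\cV'$ is bounded. So (\ref{eqn:P}) gives
$$\Big|\frac d{d\epsilon}P(E)\Big|\leq C_1|P(E)|$$
along all flow lines in $|c|\leq R$, for all $E$.

Suppose we have a good germ at $\epsilon_0$. By Lemma \ref{lm:Apriori}, along each such flow line
$$\|Z_\epsilon-Z_{\epsilon_0}\|_{\sigma_{\epsilon_0}}\leq C_2|\epsilon-\epsilon_0|,$$
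where $C_2$ depends only on the path. Lemma \ref{lm:Def} lifts all flow lines for a time $1/(2C_2)$. Properties (1) and (2) persist by uniqueness of lifts. Property (3) persists because masses and periods change by bounded factors. The time step does not depend on $\epsilon_0$, so we reach $\epsilon=1$.
\end{proof}

This proves Theorem \ref{thm:Line}.

Now consider $c=0$. By Lemma \ref{lm:Apriori}, $\nu(x,0)$ is bounded on all good germs, locally uniformly on $\cM$. The system (\ref{eqn:P}) is regular along $\cM\times\{0\}$. By Lemma \ref{lm:Def}, each lift of $Z_x$ obtained over $\cM^\circ$ therefore extends to a ball in $\cM$ of locally uniform radius. The intersection of such a ball with $\cM^\circ$ is connected. So these extensions form a covering space of $\cM$, which is trivial because $\cM$ is simply connected. With Proposition \ref{prop:Conv}, this proves Theorem \ref{thm:Main} when $\zeta\in G$.

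\subsection{Groups without scalars}\label{sec:General}

Suppose $\zeta\notin G$, and put $\tilde G=G\times\mu_3$. For $x\in H^2_{orb}([V/G])$ and $g\in G$, the functions $Y_g$ for $G$ and for $\tilde G$ coincide. This is because a genus zero cover with all monodromies in $G$ is induced from $G$. Convergence follows.

We run the proof for $\tilde G$ over the space $\cM$ of $G$. Two points need to be checked.

First, in \S\ref{sec:Periods} we use the frame $D^kY_g$, for $g\in G$ and $k=0,1,2$, and we give $D^kY_g$ the weight $\age g+k$ in place of the age. This frame is defined on $\cM$, and its $\bC[s]$-span is stable under $D$. All weights are at most $4$, which is the reason for our choice of $F_4$. So \S\ref{sec:Periods} applies without further change.

Second, $\cM$ avoids the root hyperplanes of $\tilde G$. Let $\Gamma\subset SL(2,\bC)$ be finite, and let $f$ be central in $\bC[\Gamma]$. By \cite{CBH}, the algebra $\bC\cor{X,Y}\rtimes\Gamma/([X,Y]-f)$ has a nonzero finite-dimensional module exactly when the trace of $f$ vanishes on a real or imaginary root. Let $f$ be the part of $Y_1(x,0)$ supported on $\tilde G_\ell$. It is in fact supported on $G_\ell$, and $f_1=1$. A module for $(\tilde G_\ell,f)$ restricts to one for $(G_\ell,f)$. So if $Z_x$ vanishes on a root of $\tilde G$, it vanishes on a root of $G$.

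We thus obtain stability conditions for $\tilde G$ over $\cM$. Their central charges are invariant under twisting by the characters of $\mu_3$, and so is the stability condition at $o$. By uniqueness of lifts they are all invariant. The category of equivariant objects for this action is $\cD$, and the forgetful functor is $\Ind_G^{\tilde G}$. It preserves $Z_x$ and is injective on Grothendieck groups. Induction therefore gives the required map $\cM\to\Stab(\cD)$, with the full support property. This completes the proof of Theorem \ref{thm:Main}.

\begin{thebibliography}{99}

\bibitem{Bar} S. Barannikov, {\em Quantum periods, I. Semi-infinite variations of Hodge structures}, Int. Math. Res. Not. (2001).

\bibitem{Bay} A. Bayer, {\em A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).

\bibitem{BM} A. Bayer, E. Macr\`i, {\em The space of stability conditions on the local projective plane}, Duke Math. J. 160 (2011).

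\bibitem{BMS} A. Bayer, E. Macr\`i, P. Stellari, {\em The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent. Math. 206 (2016).

\bibitem{BH} L. Borisov, R. P. Horja, {\em Mellin-Barnes integrals as Fourier-Mukai transforms}, Adv. Math. 207 (2006).

\bibitem{BDLP} P. Bousseau, P. Descombes, B. Le Floch, B. Pioline, {\em BPS dendroscopy on local $\bP^2$}, arXiv:2210.10712.

\bibitem{Bri1} T. Bridgeland, {\em Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem{Bri2} T. Bridgeland, {\em Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem{Bri3} T. Bridgeland, {\em Stability conditions and Kleinian singularities}, arXiv:math/0508257.

\bibitem{Bri4} T. Bridgeland, {\em Stability conditions on a non-compact Calabi-Yau threefold}, arXiv:math/0509048.

\bibitem{Bri5} T. Bridgeland, {\em Spaces of stability conditions}, arXiv:math/0611510.

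\bibitem{BKR} T. Bridgeland, A. King, M. Reid, {\em The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem{BrM} A. Brini, J. Ma, {\em Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.

\bibitem{BG} J. Bryan, T. Graber, {\em The crepant resolution conjecture}, arXiv:math/0610129.

\bibitem{Cho} T.-Y. Chou, {\em Stability condition on a singular surface and its resolution}, arXiv:2411.19768.

\bibitem{CIJ} T. Coates, H. Iritani, Y. Jiang, {\em The crepant transformation conjecture for toric complete intersections}, arXiv:1410.0024.

\bibitem{Cot} G. Cotti, {\em Degenerate Riemann-Hilbert-Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, Lett. Math. Phys. 111 (2021), arXiv:2011.04498.

\bibitem{CBH} W. Crawley-Boevey, M. Holland, {\em Noncommutative deformations of Kleinian singularities}, Duke Math. J. 92 (1998).

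\bibitem{Dou} M. Douglas, {\em Dirichlet branes, homological mirror symmetry, and stability}, Proceedings of the ICM, Beijing, 2002.

\bibitem{HL} D. Halpern-Leistner, {\em The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Hu} X. Hu, {\em The quantum McKay correspondence for singularities of type D}, Adv. Math. (2013).

\bibitem{Iri1} H. Iritani, {\em Ruan's conjecture and integral structures in quantum cohomology}, arXiv:0809.2749.

\bibitem{Iri2} H. Iritani, {\em Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem{JK} T. Jarvis, T. Kimura, {\em Orbifold quantum cohomology of the classifying space of a finite group}, Contemp. Math. 310 (2002).

\bibitem{KQ} A. King, Y. Qiu, {\em Exchange graphs and Ext quivers}, Adv. Math. 285 (2015).

\bibitem{KV} A. Kresch, A. Vistoli, {\em On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

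\bibitem{LPR} B. Le Floch, B. Pioline, R. Raj, {\em BPS dendroscopy on local $\bP^1\times\bP^1$}, arXiv:2412.07680.

\bibitem{LR} B. Lim, F. Rota, {\em Characteristic classes and stability conditions for projective Kleinian orbisurfaces}, arXiv:2001.09139.

\bibitem{MMS} E. Macr\`i, S. Mehrotra, P. Stellari, {\em Inducing stability conditions}, J. Algebraic Geom. 18 (2009).

\bibitem{Nak} H. Nakajima, {\em Instantons on ALE spaces, quiver varieties, and Kac-Moody algebras}, Duke Math. J. 76 (1994).

\bibitem{Pol} A. Polishchuk, {\em Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem{Rua} Y. Ruan, {\em The cohomology ring of crepant resolutions of orbifolds}, Contemp. Math. 403 (2006).

\bibitem{SY} Y. Sekiya, K. Yamaura, {\em Tilting theoretical approach to moduli spaces over preprojective algebras}, Algebr. Represent. Theory 16 (2013).

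\bibitem{Tse} H.-H. Tseng, {\em Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\bibitem{Zho} J. Zhou, {\em Crepant resolution conjecture in all genera for type A singularities}, arXiv:0811.2023.

\end{thebibliography}

\end{document}
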